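\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\F{{\mathbf F}}
\def\A{{\cal A}}
\def\eps{\varepsilon}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newenvironment{stmt}[1]{\head{#1}\begingroup\it}{\endgroup\par\medskip}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\title{\bf Pairwise independent joinings of group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine which representations of a group can carry a pairwise
independent joining. In particular, Host's theorem extends to all locally
compact groups: a mixing action whose Koopman representation is disjoint
from the regular one has no nontrivial pairwise independent self-joinings.
For automorphisms, the absence of such joinings passes to every weakly
mixing extension with relatively singular spectrum. We also find all
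possible sets of orders of such joinings. The odd properties $S(2m,2m+1)$
are all different, which settles a question left open by Ryzhikov, and even
for commutative groups they do not imply the even ones.

Bibliography: 15 titles.

\medskip
Key words and phrases: {\it pairwise independent joinings, singular
spectrum, regular representation, recurrent cocycles, even and odd tensor
simplicity.}
\end{abstract}

\section{Introduction}

Let $G$ be a second countable topological group, for example a countable
one. It need not be commutative or amenable. An action of $G$ is a
continuous homomorphism $\Psi$ from $G$ to the automorphism group of a
standard probability space $(X,\mu)$. Its Koopman representation is always
taken in the space $L_2^0(\mu)$ of functions with zero mean. A joining of
several actions is an invariant measure on the product of their spaces that
has the given marginals. It is {\it trivial} if it is the product measure,
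and {\it pairwise independent} if any two coordinates are independent. As
in \cite{R}, we say that $\Psi$ has the {\it JR-property} (also called PID)
if its pairwise independent self-joinings of all orders are trivial.

Del Junco and Rudolph \cite{JR} introduced this property and lifted it to
weakly mixing compact extensions. Host \cite{H} proved it for weakly mixing
automorphisms with singular spectrum, and Ryzhikov \cite{R} lifted it to
generic extensions. For mixing commutative actions it implies multiple
mixing. Rokhlin's problem on multiple mixing has recently been solved
\cite{O}, but that proof treats limits of off-diagonal measures and does
not give the JR-property.

Three questions arise. What is the spectral obstruction for a general
group, where Host's harmonic analysis on the dual group is unavailable?
Singularity is insufficient already for $\Z^2$, as the Bernoulli shift over
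the quotient $\Z^2/\Z$ shows. Which individual extensions keep the
JR-property? And in which orders can nontrivial joinings occur? The purpose
of this paper is to answer the first and third questions and to give a
general criterion for the second.

Denote by $\lambda_L$ the left regular representation of a locally compact
second countable group $L$. A {\it Haar representation} of $G$ is one of
the form
$$ {\rm Ind}_D^G(\lambda_L\circ\varphi), $$
where $D\subset G$ is an open subgroup and $\varphi:D\to L$ is a continuous
homomorphism with dense image. Examples are $\ell_2(G/D)$ and, for locally
compact $G$, the representation $\lambda_G$. Given a pairwise independent
joining of three actions on $X_1,X_2,X_3$, its {\it support}
$E_1\subset L_2^0(X_1)$ is the closed span of the conditional expectations
${\bf E}(f_2f_3\,|\,X_1)$, where $f_i\in L_2^0(X_i)$. The supports
$E_2,E_3$ are defined in the same way. The joining is trivial exactly when
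$E_1=0$.

\begin{stmt}{Theorem 1.1.}
Each support of a pairwise independent joining of three actions of $G$ is a
direct sum of subrepresentations of multiples of Haar representations. If
$G$ is locally compact and one of the actions is mixing, then each support
embeds in a multiple of $\lambda_G$.
\end{stmt}

The converse also holds: every nonzero subrepresentation of a Haar
representation is detected by some joining (Proposition 4.3).

\begin{stmt}{Corollary 1.2.}
An action whose Koopman representation is disjoint from all Haar
representations has the JR-property. So does a mixing action of a locally
compact group $G$ whose Koopman representation is disjoint from
$\lambda_G$.
\end{stmt}

For $G=\Z$ this is Host's theorem, with a different proof. I know of no
earlier version for general noncommutative groups. There is a parallel in
entropy theory, where positive entropy forces a piece of the regular
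representation (Hayes \cite{Ha}, Seward \cite{S}).

\begin{stmt}{Theorem 1.3.}
Let $\Psi$ be a weakly mixing action of $G=\Z$, or a mixing action of any
countable group $G$. Suppose that a factor $\A$ has the JR-property and
$\Psi$ does not. Then there is a nonzero $f\in L_2(\mu)$ with
$$ {\bf E}(f\,|\,\A)=0,\qquad
\sum_{g\in G}\|{\bf E}(f\cdot gf\,|\,\A)\|_2^2<\infty. \eqno(1) $$
\end{stmt}

We call an extension {\it relatively singular} if it has no such function.
Compact extensions and generic extensions of automorphisms are of this
kind, so Theorem 1.3 contains the three results of \cite{JR}, \cite{H},
\cite{R} quoted above.

An action has the property $S(n-1,n)$, $n\ge3$, if every self-joining of
order $n$ in which any $n-1$ coordinates are independent is trivial. Let
$N(\Psi)$ be the set of $n$ for which this fails. For even $n$ all these
properties are equivalent \cite{K}, \cite{R97}. Whether they are equivalent
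for odd $n$ is stated as an open question in \cite[\S2]{R}. The known
actions that separate odd orders from even ones are noncommutative
\cite{R96}, \cite{R24}.

\begin{stmt}{Theorem 1.4.}
For every action, $N(\Psi)$ is one of the sets
$$ \emptyset,\qquad N_\infty=\{4,6,8,\dots\},\qquad
N_q=N_\infty\cup\{q,q+2,\dots\}\quad(q\ge3\mbox{ odd}). $$
Each $N_q$ is realized by a weakly mixing action of a finitely generated
amenable group. The set $N_\infty$ is realized by a weakly mixing action of
a countable commutative group.
\end{stmt}

The main open problem of the subject, posed in \cite{JR}, asks whether
every weakly mixing automorphism with zero entropy has the JR-property.
It is not solved here. Theorem 1.3 shows that a counterexample must have a
function (1) over each of its factors with the JR-property.

\section{The JR-property and the orders of joinings}

All functions and Hilbert spaces below are real. The statements about
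complex representations follow by complexification.

Call a joining of $n\ge3$ actions {\it admissible} if any $n-1$ coordinates
are independent. Such a joining is trivial if and only if
$\int f_1\otimes\dots\otimes f_n\,d\nu=0$ for all bounded $f_i$ with zero
mean. By induction on the order, the JR-property means that
$N(\Psi)=\emptyset$. Merging the last $n-2$ coordinates of a nontrivial
admissible joining gives a nontrivial pairwise independent joining of three
actions. Hence Corollary 1.2 follows from Theorem 1.1.

The next statement is due in essence to King \cite{K} and Ryzhikov
\cite{R93}, \cite{R97}. We recall the argument, which works for any group.

\begin{stmt}{Theorem 2.1.}
{\rm (i)} If $\Psi$ has the JR-property, then every pairwise independent
joining of $\Psi$ with two arbitrary actions is trivial.

{\rm (ii)} If $n\in N(\Psi)$, then $4\in N(\Psi)$ and $n+2\in N(\Psi)$.
\end{stmt}

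Proof. Let $\nu$ be a nontrivial admissible joining on
$X_1\times\dots\times X_n$, and let
$J:L_2(X_1\times X_2)\to L_2(X_3\times\dots\times X_n)$ be the conditional
expectation. The formula
$$ \int f_1\otimes f_2\otimes f_1'\otimes f_2'\,d\eta=
\langle J(f_1\otimes f_2),J(f_1'\otimes f_2')\rangle $$
defines a joining $\eta$ on $X_1\times X_2\times X_1\times X_2$. It is
admissible, because $J(1\otimes f_2)$ and $J(f_1\otimes1)$ are constants.
Choose bounded $f_2,\dots,f_n$ with zero mean such that
$u={\bf E}_\nu(f_2\cdots f_n\,|\,X_1)\neq0$. Then $u$ has zero mean and
$J(u\otimes f_2)\ne0$, so $\eta$ is nontrivial. Applying the same
construction to $\eta$, with the two copies of $X_1$ listed first, we get a
nontrivial admissible joining on $X_1^4$. This proves (i) and the first
half of (ii).

Now join $\nu$ and $\eta$ relatively independently over their first
coordinate, and then discard that coordinate. The result has order $n+2$.
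The integral of $F\otimes F'$ against it is
$\langle{\bf E}_\nu(F|X_1),{\bf E}_\eta(F'|X_1)\rangle$. If $F$ or $F'$
does not depend on one of its variables, then the corresponding expectation
is constant. So the joining is admissible. For $F=f_2\otimes\dots\otimes
f_n$ and $F'=f_2\otimes u\otimes f_2$ the integral is
$\|J(u\otimes f_2)\|^2>0$. \qed

Part (ii) gives the first assertion of Theorem 1.4.

\head{The form of a joining.} Let $H_1,H_2,H_3$ be separable Hilbert
spaces. By a {\it form} we mean a trilinear form $\Lambda$ on them for
which there are contractions $P_i:H_j\otimes H_k\to H_i$,
$\{i,j,k\}=\{1,2,3\}$, such that
$$ \Lambda(f_1,f_2,f_3)=\langle f_i,P_i(f_j\otimes f_k)\rangle,
\qquad i=1,2,3. $$
If three representations of a group preserve $\Lambda$, then the $P_i$ are
intertwining operators. A form is {\it nondegenerate} if each $P_i$ has
dense image. Equivalently, no nonzero vector of any $H_i$ annihilates
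$\Lambda$.

A pairwise independent joining $\nu$ embeds $L_2^0(X_j)\otimes L_2^0(X_k)$
isometrically in $L_2(\nu)$. Therefore $\int f_1f_2f_3\,d\nu$ is an
invariant form on the spaces $L_2^0(X_i)$, and the $P_i$ are conditional
expectations. These are the intertwinings of tensor products studied in
\cite{R93}, \cite{R97}. The restriction of the form to the supports $E_i$
is nondegenerate. Theorem 1.1 uses nothing else about $\nu$.

\section{Decay of correlations forces the regular representation}

\begin{stmt}{Theorem 3.1.}
Let continuous orthogonal representations $\pi_1,\pi_2,\pi_3$ of a locally
compact second countable group $L$ preserve a nondegenerate form. If the
matrix coefficients of $\pi_1$ vanish at infinity, then each $\pi_i$ embeds
in a multiple of $\lambda_L$.
\end{stmt}

Proof. Integrals over $L$ are taken with respect to left Haar measure. For
a vector $v$ of a representation $\pi$ and a nonnegative $\xi\in C_c(L)$,
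put
$$ K_v(s,t)=\langle\pi(s)v,\pi(t)v\rangle,\qquad
Q_v(\xi)=\iint K_v(s,t)^2\,\xi(s)\xi(t)\,ds\,dt. $$
The number $Q_v(\xi)$ is the squared Hilbert--Schmidt norm of the operator
$$ \rho_v=\int\xi(s)\,\langle\,\cdot\,,\pi(s)v\rangle\,\pi(s)v\,ds. $$
For an intertwining contraction $P$ we have $\rho_{Pv}=P\rho_vP^*$, whence
$$ Q_{Pv}(\xi)\le Q_v(\xi). \eqno(2) $$
Call $v$ {\it good} if $Q_v(\xi)\le C\|\xi\|_2^2$ for some $C$ and all
$\xi$. Call $v$ a {\it Bessel vector} if
$\|\int\eta(s)\pi(s)v\,ds\|\le C\|\eta\|_2$ for some $C$ and all
$\eta\in C_c(L)$. Bounded intertwining operators send Bessel vectors to
Bessel vectors.

\head{Good vectors span $H_2$ and $H_3$.} Fix a unit vector $f\in H_1$. The
operator $A_f:H_2\to H_3$, $A_fg=P_3(f\otimes g)$, is Hilbert--Schmidt,
since its matrix is the tensor $P_1^*f$. Its adjoint is
$h\mapsto P_2(f\otimes h)$. Let $g,h$ be unit singular vectors of $A_f$
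with a singular value $\kappa>0$:
$$ P_3(f\otimes g)=\kappa h,\qquad P_2(f\otimes h)=\kappa g. $$
There is a compact set $W\subset L$ such that $K_f(s,t)^2\le\kappa^4/2$
whenever $s^{-1}t\notin W$. If $\Delta$ is the modular function, then the
Cauchy--Schwarz inequality gives
$$ \iint_{s^{-1}t\in W}\xi(s)\xi(t)\,ds\,dt=
\int_W\!\int\xi(s)\xi(su)\,ds\,du\le M\|\xi\|_2^2, $$
where $M=\int_W\Delta(u)^{-1/2}du$. Using (2) and
$K_{f\otimes g}=K_fK_g$, we obtain
$$ \kappa^4Q_h(\xi)\le\iint K_f^2K_g^2\,\xi(s)\xi(t)\,ds\,dt
\le\frac{\kappa^4}{2}Q_g(\xi)+M\|\xi\|_2^2. $$
The same inequality holds with $g$ and $h$ interchanged. All the terms are
finite, so adding the two inequalities yields
$$ Q_g(\xi)+Q_h(\xi)\le4M\kappa^{-4}\|\xi\|_2^2. $$
Thus $g$ and $h$ are good. The singular vectors span the closures of the
images of $A_f^*$ and $A_f$. By nondegeneracy, as $f$ varies they span
$H_2$ and $H_3$.

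\head{Bessel vectors span all three spaces.} For $g\in H_2$ and $h\in H_3$
we have
$$ \Big\|\int\eta(s)\,\pi_2(s)g\otimes\pi_3(s)h\,ds\Big\|^2
=\iint K_gK_h\,\eta(s)\eta(t)\,ds\,dt
\le\sqrt{Q_g(|\eta|)\,Q_h(|\eta|)}. $$
So if $g$ and $h$ are good, then $g\otimes h$ and $P_1(g\otimes h)$ are
Bessel vectors. The latter vectors span $H_1$.

Let $f\in H_1$ be a Bessel vector with constant $C$, and let $u$ be any
vector of a representation $\pi$. Denote by $u_j(s)$ the coordinates of
$\pi(s)u$ in an orthonormal basis. Then
$$ \Big\|\int\eta(s)\,\pi_1(s)f\otimes\pi(s)u\,ds\Big\|^2
=\sum_j\Big\|\int\eta(s)u_j(s)\,\pi_1(s)f\,ds\Big\|^2
\le C^2\|u\|^2\|\eta\|_2^2. $$
Hence $f\otimes u$ is a Bessel vector. Applying $P_2$ and $P_3$, we see
that Bessel vectors span $H_2$ and $H_3$ as well.

\head{Conclusion.} A Bessel vector $v\in H_i$ defines a bounded operator
$\eta\mapsto\int\eta(s)\pi_i(s)v\,ds$ from $L_2(L)$ to $H_i$. It
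intertwines $\lambda_L$ with $\pi_i$, and the closure of its image contains
$v$. Taking a countable spanning family of such vectors with suitable
weights, we get a bounded intertwining operator with dense image from a
multiple of $\lambda_L$ to $\pi_i$. Its polar decomposition gives the
required embedding. \qed

This proves the second assertion of Theorem 1.1.

\section{Indecomposable forms have locally compact symmetry groups}

We now remove the mixing assumption. The point is that a form splits
canonically into pieces, and on each piece the decay of correlations holds
automatically for a suitable group.

Let $\Lambda$ be nondegenerate. A {\it summand} of $\Lambda$ is a triple
$e=(e_1,e_2,e_3)$ of orthogonal projections such that
$$ \Lambda(e_1f,g,h)=\Lambda(f,e_2g,h)=\Lambda(f,g,e_3h) \eqno(3) $$
for all $f,g,h$. Each $e_i$ determines the other two. A nonzero form is
{\it indecomposable} if its only summands are $0$ and $1$.

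\begin{stmt}{Lemma 4.1.}
The minimal nonzero summands $e^\alpha$ are mutually orthogonal, and their
sum is $1$. Thus $\Lambda$ is the direct sum of indecomposable
nondegenerate forms $\Lambda_\alpha$ on the spaces
$H_i^\alpha=e_i^\alpha H_i$.
\end{stmt}

Proof. For two summands $e,e'$, relation (3) gives
$$ \Lambda(e_1e_1'f,g,h)=\Lambda(f,e_2g,e_3'h)=\Lambda(e_1'e_1f,g,h). $$
So $e_1$ and $e_1'$ commute, and likewise for the other components.
Products, complements and strong limits of summands are summands. Hence the
summands form a complete Boolean algebra, and we must show that it is
atomic.

Suppose there is no atom below some $e\neq0$. Choose $f=e_1f$, $g$, $h$
with $\Lambda(f,g,h)\ne0$. The function $e'\mapsto\|e_1'f\|^2$ is a
completely additive measure on the atomless algebra of summands $e'\le e$.
So for any $\delta>0$ we can split $e$ into finitely many summands $e^j$
with $\|e_1^jf\|\le\delta$. Then
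$$ |\Lambda(f,g,h)|=\Big|\sum_j\Lambda(e_1^jf,e_2^jg,e_3^jh)\Big|
\le\delta\sum_j\|e_2^jg\|\,\|e_3^jh\|\le\delta\|g\|\,\|h\|, $$
which is false for small $\delta$. Finally, a summand of $\Lambda_\alpha$
extended by zero is a summand of $\Lambda$, so $\Lambda_\alpha$ is
indecomposable. \qed

Let $Aut(\Lambda)$ be the group of all triples of orthogonal operators that
preserve $\Lambda$. We give it the weak operator topology, which coincides
on it with the strong one.

\begin{stmt}{Lemma 4.2.}
If $\Lambda$ is nondegenerate and indecomposable, then $Aut(\Lambda)$ is
locally compact, and the matrix coefficients of its three natural
representations vanish at infinity.
\end{stmt}

Proof. Let $A=(A_1,A_2,A_3)$ be a weak limit of elements $U$ of
$Aut(\Lambda)$. We have
$$ \Lambda(U_1f,g,h)=\Lambda(f,U_2^*g,U_3^*h)
=\langle P_1^*f,\,U_2^*g\otimes U_3^*h\rangle. $$
A tensor product of bounded weakly convergent sequences converges weakly.
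Passing to the limit here, and in the same identity for $U^{-1}$, gives
$$ \Lambda(A_1f,g,h)=\Lambda(f,A_2^*g,A_3^*h),\qquad
\Lambda(A_1^*f,g,h)=\Lambda(f,A_2g,A_3h). \eqno(4) $$
Analogous identities hold for the other two positions.

Put $C_i=A_i^*A_i$. By the second identity in (4) and its analogues,
$$ \Lambda(C_1f,g,h)=\Lambda(f,C_2g,h)=\Lambda(f,g,C_3h)
=\Lambda(A_1f,A_2g,A_3h). \eqno(5) $$
By the first identity in (4), the last expression equals
$\Lambda(f,C_2g,C_3h)$. By (5) applied twice, this is
$\Lambda(C_1^2f,g,h)$. Hence $C_1^2=C_1$, and similarly for $C_2$ and
$C_3$. So $A^*A$ is a summand and must be $0$ or $1$. The same is true of
$AA^*$. If $A\ne0$, then all the $A_i$ are orthogonal, and
$A\in Aut(\Lambda)$ by (5).

We have shown that $Aut(\Lambda)\cup\{0\}$ is weakly closed, and therefore
compact and metrizable. So $Aut(\Lambda)$ is locally compact and second
countable. A matrix coefficient is continuous on this compact set and is
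zero at $0$, so it vanishes at infinity. \qed

\head{Proof of Theorem 1.1.} Apply Lemma 4.1 to the form of the joining on
$E_1\times E_2\times E_3$. The group $G$ permutes the summands $e^\alpha$.
Fix $\alpha$ and let $D$ be its stabilizer. For a nonzero
$f\in E_1^\alpha$, the subgroup $D$ contains every $s$ with
$\langle sf,f\rangle\ne0$, so it is open. Restriction defines a continuous
homomorphism $\varphi:D\to Aut(\Lambda_\alpha)$. Let $L$ be the closure of
its image. By Lemma 4.2 and Theorem 3.1, the representation of $L$ in
$E_i^\alpha$ embeds in a multiple of $\lambda_L$. Therefore the
representation of $G$ in $\bigoplus_{s\in G/D}sE_i^\alpha$ embeds in a
multiple of ${\rm Ind}_D^G(\lambda_L\circ\varphi)$. It remains to sum over
the orbits of summands. \qed

\head{The groups $\Z$ and $\Z^d$.} A homomorphism from $\Z$ to a locally
compact group either has relatively compact image or is an isomorphism onto
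a discrete subgroup (Weil's lemma, \cite[Theorem 9.1]{HR}). So a Haar
representation of $\Z$ is $\lambda_\Z$ or has discrete spectrum. This gives
Host's theorem.

For $G=\Z^d$, a Haar representation is the restriction to $G$ of the
regular representation of $L'=(G\times L)/\{(s,\varphi(s)^{-1}):s\in D\}$,
in which $G$ has dense image. The dual of $L'$ injects continuously into
the torus, so it is a Lie group with countably many components. Plancherel's
theorem now gives the following. {\it A weakly mixing $\Z^d$-action has the
JR-property if its maximal spectral type is singular to the Lebesgue measure
of every affine subspace of positive dimension, taken modulo $\Z^d$.}

\head{Sharpness.} One copy of the regular representation can be enough to
destroy the JR-property. The action of the multiplicative group $\Q^*$ on
the dual of $\Q$ is mixing, its Koopman representation is $\lambda_{\Q^*}$,
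and it has the joining $x+y+z=0$. More generally, nothing can be removed
from the list of Haar representations.

\begin{stmt}{Proposition 4.3.}
Every Haar representation of $G$ is realized in a subspace of $L_2^0$ of
some action in such a way that each nonzero vector of this subspace has a
nonzero projection to the support of some pairwise independent self-joining
of order $3$.
\end{stmt}

Proof. The representation acts in $L_2(\Omega,m)$. Here $\Omega$ is the
disjoint union of copies of $L$ indexed by $G/D$, the measure $m$ is left
Haar measure on each copy, and $G$ maps copies to copies by left
translations. Consider the Poisson process on $(\Omega,m)$ whose points
$a$ carry independent fair signs $\eps_a$. The map
$f\mapsto\tilde f=\sum_a\eps_af(a)$ extends to an equivariant isometry of
$L_2(\Omega,m)$ into $L_2^0$.

Fix a compact symmetric neighbourhood $U$ of the identity in $L$, and take
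three independent Poisson configurations. Call points $a,b,c$ of the first,
second and third configurations {\it linked} if $b,c\in aU$ and the three
configurations have no other points in $aU^2$. Distinct linked triples are
disjoint. Choose the signs uniformly and independently, subject only to
$\eps_a\eps_b\eps_c=1$ for each linked triple. This is a pairwise
independent self-joining $\nu_U$. For $g,h\in C_c(\Omega)$, Mecke's formula
gives
$$ \int\tilde f\otimes\tilde g\otimes\tilde h\,d\nu_U=
e^{-3m(U^2)}\int f(a)\Big(\int_{aU}g\,dm\Big)\Big(\int_{aU}h\,dm\Big)dm(a).$$
As $U$ shrinks, the last integral divided by $m(U)^2$ tends to
$\int fgh\,dm$. If $f\neq0$, this limit is nonzero for suitable $g,h$. \qed

\section{Relatively singular extensions preserve the JR-property}

\head{Proof of Theorem 1.3.} Let $\nu$ be a nontrivial pairwise independent
joining of $\Psi$, acting on $X_1$, with two actions on $X_2$ and $X_3$.
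Under either hypothesis, Theorem 1.1 shows that $E_1$ embeds in a multiple
of $\ell_2(G)$. For $G=\Z$ this uses weak mixing to exclude discrete
spectrum, and it amounts to Host's result.

By polar decomposition, $(\ker P_1)^\perp$ is equivalent to $E_1$, so it
embeds in a multiple of $\ell_2(G)$ too. Project onto it a standard basis
vector that is not orthogonal to it. We get
$w\in L_2^0(X_2)\otimes L_2^0(X_3)$ such that $f=P_1w\ne0$ and
$$ \Big\|\sum_gc_g\,gw\Big\|^2\le\sum_gc_g^2 $$
for all finite families of numbers $c_g$.

By Theorem 2.1(i), the factor $\A$ is independent of $X_2\times X_3$.
Hence ${\bf E}(f|\A)={\bf E}(w|\A)=0$. The same independence allows us to
replace the numbers $c_g$ by bounded $\A$-measurable functions $a_g$:
$$ \Big\|\sum_ga_g\cdot gw\Big\|^2_{L_2(\nu)}\le\sum_g\|a_g\|_2^2. $$
Since ${\bf E}(gw|X_1)=gf$, it follows that
$$ \sum_g\int a_g\,{\bf E}(f\cdot gf|\A)\,d\mu
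=\int f\sum_ga_g\cdot gw\,d\nu
\le\|f\|_2\Big(\sum_g\|a_g\|_2^2\Big)^{1/2}. $$
By duality, the sum in (1) is at most $\|f\|_2^2$. \qed

Consider a skew product $R(x,y)=(Sx,R_xy)$, and write
$C(x,p)=R_{S^{p-1}x}\cdots R_x$. The cocycle is {\it recurrent} (locally
rigid, in the terminology of \cite{R}) if the following holds for every set
$B$ of positive measure and every neighbourhood $V$ of the identity in the
automorphism group of the fibre. For almost every $x\in B$ there are
infinitely many $p$ with $S^px\in B$ and $C(x,p)\in V$.

\begin{stmt}{Corollary 5.1.}
If $S$ has the JR-property, then so does every weakly mixing extension of
$S$ by a recurrent cocycle.
\end{stmt}

Proof. Suppose that $f\neq0$ satisfies (1), and put $f_x=f(x,\cdot)$. For
almost every $x$ we then have
$$ \langle f_x,\,f_{S^px}\circ C(x,p)\rangle\to0,\qquad p\to\infty. $$
Choose $u\ne0$ such that $B=\{x:\|f_x-u\|<\|u\|/10\}$ has positive measure,
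and let $V=\{T:\|u\circ T-u\|<\|u\|/10\}$. If $x,S^px\in B$ and
$C(x,p)\in V$, then the scalar product above exceeds $\|u\|^2/2$. This
contradicts recurrence. \qed

Cocycles with values in a compact group are recurrent by Poincar\'e's
theorem, which recovers the result of \cite{JR}. The generic extension of a
weakly mixing automorphism is weakly mixing and has a recurrent cocycle
\cite[Theorem 4.1]{R}, which recovers the main theorem of \cite{R}.

The corollary also applies to explicit extensions, with no condition on the
fibre. Let $T_t$ be any flow, for instance a Bernoulli flow, and let $\psi$
be integrable with zero mean. By Atkinson's theorem \cite{A}, the cocycle
$T_{\psi(x)}$ over an ergodic $S$ is recurrent. So the skew product
$(Sx,T_{\psi(x)}y)$ inherits the JR-property from $S$ whenever it is weakly
mixing. For the lifting of multiple mixing to extensions of this kind, see
\cite{R97b}.

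\section{Odd and even properties}

It remains to construct the examples in Theorem 1.4. Both constructions
develop the idea of \cite{R96}, where joinings of odd order are excluded by
group elements that change the signs of characters. We use one simple
lemma.

\begin{stmt}{Lemma 6.1.}
Let $\nu$ be an admissible self-joining, let $f_1,\dots,f_n$ be bounded
functions, and let $i\ne j$. Suppose that elements $g_1,g_2,\dots$ of the
group fix $f_j$, and that the functions $g_1f_i,g_2f_i,\dots$ are pairwise
orthogonal. Then $\int f_1\otimes\dots\otimes f_n\,d\nu=0$.
\end{stmt}

Proof. The coordinates other than the $j$th are independent. So the
functions $\prod_{l\ne j}g_rf_l(x_l)$, $r=1,2,\dots$, are pairwise
orthogonal in $L_2(\nu)$ and have equal norms. By invariance, the scalar
product of each of them with $f_j(x_j)$ is the integral in question.
Bessel's inequality forces it to be zero. \qed

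\head{An action with $N(\Psi)=N_q$.} Let $q\geq3$ be odd, and let
$$ A=\{a\in\F_2^q:\ a_1+\dots+a_q=0\}. $$
Call a list of colours $j_1,\dots,j_n\in\{1,\dots,q\}$ {\it balanced} if
$a_{j_1}+\dots+a_{j_n}=0$ for all $a\in A$. This means that the
multiplicities of the $q$ colours in the list are all even or all odd. So a
balanced list of length $n\ge3$ exists if and only if $n\in N_q$.

Let $S$ be a weakly mixing automorphism of $(B,\beta)$ with singular
spectrum. It has the JR-property. Fix a measurable colouring
$c:B\to\{1,\dots,q\}$ that takes each value with positive probability. On
$X=B\times\F_2^{\Z\times\Z}$, with the product of $\beta$ and Haar measure,
consider the following transformations of the points $(b,(y_{k,m}))$:
\begin{itemize}
\item the map $T(b,(y_{k,m}))=(Sb,(y_{k+1,m}))$;
\item the shift of the row $k=0$, and the transposition of $y_{0,0}$ and
$y_{0,1}$;
\item for each $a\in A$, the map that adds $a_{c(b)}$ to $y_{0,0}$.
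\end{itemize}
Let $\Psi$ be the action of the group they generate. The last two kinds of
generators generate an extension of a locally finite group by $\Z$. Its
conjugates by distinct powers of $T$ act on different rows and commute.
Hence the whole group is amenable. The action is weakly mixing because $T$
is. The group contains all finitary permutations of each row. For each site
$(k,m)$ and each $a\in A$, it also contains the {\it flip} that adds
$a_{c(S^kb)}$ to $y_{k,m}$.

Suppose $n\in N_q$. Choose $b_1,\dots,b_n$ independently. Given these
points, choose the vectors $(y^1_{k,m},\dots,y^n_{k,m})$ independently for
different sites. If the list $c(S^kb_1),\dots,c(S^kb_n)$ is balanced, take
the vector to be uniform among those with zero sum. Otherwise take it to be
uniform in $\F_2^n$. This measure is invariant under all the generators,
and any $n-1$ of its coordinates are independent. The expectation of
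$(-1)^{y^1_{0,0}+\dots+y^n_{0,0}}$ is the probability of a balanced list,
which is positive. So $n\in N(\Psi)$.

Now suppose $n\notin N_q$, and let $\nu$ be an admissible self-joining of
order $n$. For a finite set $F$ of sites, put
$\chi_F=(-1)^{\sum_{s\in F}y_s}$. It suffices to compute
$$ I=\int f_1\otimes\dots\otimes f_n\,d\nu,\qquad
f_i=\phi_i(b)\chi_{F_i}(y), $$
for bounded $\phi_i$. By Theorem 2.1(i), applied to $T$, the point $b_i$ is
independent of the other $n-1$ coordinates taken together. So if some $F_i$
is empty, then $I$ has the same value as for the product measure. Otherwise
we must show that $I=0$.

If $F_i\setminus F_j$ contains a site $s$, apply Lemma 6.1 to the
transpositions of $s$ with the sites of the same row that lie outside
$F_i\cup F_j$. This gives $I=0$. In the remaining case all the $F_i$ are
equal and contain some site $(k,m)$. By linearity we may assume that
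$\phi_i$ is supported on a set $\{b:c(S^kb)=j_i\}$. The list
$j_1,\dots,j_n$ is not balanced, so some flip at $(k,m)$ multiplies the
integrand by $-1$. Again $I=0$. Thus $\nu$ is trivial, and $N(\Psi)=N_q$.

\head{A commutative action with $N(\Psi)=N_\infty$.} Let $V$ be the
$\F_2$-algebra with basis $t^r$, $r\in\Q\cap[0,1]$, in which
$t^rt^s=t^{r+s}$ if $r+s\le1$, and $t^rt^s=0$ otherwise. Write $t=t^1$. For
$\gamma\neq0$, let $v(\gamma)$ be the least exponent occurring in $\gamma$.
Elements with $v>0$ are nilpotent, so $G=\{g\ne0:v(g)=0\}$ is a countable
commutative group under multiplication.

The set
$$ X=\{w\in{\rm Hom}(V,\F_2):\ w(t)=1\} $$
is a coset of a compact group. Since $gt=t$ for $g\in G$, the formula
$(gw)(\gamma)=w(g^{-1}\gamma)$ defines an affine action $\Psi$ on $X$ that
preserves Haar measure. Put $\chi_\gamma(w)=(-1)^{w(\gamma)}$. Then
$$ g\chi_\gamma=\chi_{g\gamma},\qquad\chi_{\gamma+t}=-\chi_\gamma, $$
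and $\chi_\gamma\perp\chi_{\gamma'}$ unless $\gamma-\gamma'\in\{0,t\}$. Up
to sign, the functions $\chi_\gamma$ with $v(\gamma)<1$ form an orthonormal
basis of $L_2^0$. For rational $s\in(0,1]$ let $g_s=1+t^s$. The
multiplication rule gives three facts:
\begin{itemize}
\item the functions $g_s\chi_\gamma$ with $s<1-v(\gamma)$ are pairwise
orthogonal;
\item $g_s\chi_\gamma=-\chi_\gamma$ for $s=1-v(\gamma)$;
\item $g_s\chi_\gamma=\chi_\gamma$ for $s>1-v(\gamma)$.
\end{itemize}
By the first fact and Bessel's inequality, a finite-dimensional invariant
subspace of $L_2^0$ is orthogonal to every basis vector. So $\Psi$ is
weakly mixing.

For even $n\geq4$, Haar measure on the set
$\{w_1+\dots+w_n=0\}\subset X^n$ is a nontrivial admissible self-joining.
Let $n$ be odd, let $\nu$ be an admissible self-joining of order $n$, and
consider
$$ I=\int\chi_{\gamma_1}\otimes\dots\otimes\chi_{\gamma_n}\,d\nu,
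\qquad v(\gamma_i)<1. $$
If $v(\gamma_i)<v(\gamma_j)$ for some $i,j$, then Lemma 6.1 applies to the
elements $g_s$ with $1-v(\gamma_j)<s<1-v(\gamma_i)$, and $I=0$. If all the
$v(\gamma_i)$ equal $r$, then invariance under $g_{1-r}$ gives
$I=(-1)^nI$, and again $I=0$. So $\nu$ is trivial, and
$N(\Psi)=N_\infty$. This completes the proof of Theorem 1.4.

\medskip
For commutative actions, minimal self-joinings of order 3 imply minimal
self-joinings of all orders (see \cite{GHR} for automorphisms). The last
example shows that there is no analogous statement for pairwise
independent joinings. Hence any proof that $S(2,3)$ implies the JR-property
for weakly mixing automorphisms must use more than commutativity. That
implication remains open, and so does the existence of commutative actions
with $N(\Psi)=N_q$ for $q\ge5$.

\end{document}
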